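\documentclass[12pt]{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\def\M{\mathcal{M}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\St{\mathbb{S}^\circ}
\def\e{\varepsilon}
\def\tr{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Deforming non-commutative $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 46L52, 46L36, 46H25, 46B04, 46B70}

\begin{document}

\begin{abstract}
Let $\M$ be a factor of type III$_1$. We show that the spaces $L^p(\M)$ are the only reflexive ``symmetric spaces'' over $\M$. Precisely, if the unit sphere of a reflexive Banach $\M$-bimodule is homeomorphic to that of $L^2(\M)$ through a map commuting with left and right multiplication by unitaries, then the bimodule is isometric to $L^p(\M)$ for some $1<p<\infty$, with the right action twisted by a modular automorphism.

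We also determine all deformations of these bimodules. They form a complex strip, and any Banach bimodule at Kadets distance less than $1/2$ from one of them is isometric to one of them. Thus the strip is the connected component of $L^2(\M)$ in the space of all Banach bimodules.

The method turns a continuity hypothesis into a quadratic estimate, from which the modular group can be recovered. In the Hilbertian case it gives a short proof of the recent theorem of Houdayer and Marrakchi that Connes' bicentralizer is trivial.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the Banach bimodules that can replace the noncommutative $L^p$ spaces when there is no trace.

Over a semifinite von Neumann algebra there are many. Each symmetric function space gives a bimodule of measurable operators, and one can move from $L^p$ towards Orlicz or Lorentz spaces in infinitely many independent directions. Differentiating an interpolation scale through $L^p$ gives a self-extension of $L^p$, and Kalton \cite{kalton} proved that for function spaces this accounts, essentially, for all real centralizers. Cabello S\'anchez, Castillo, Goldstein and Su\'arez de la Fuente \cite{ccgs} transferred these extensions to all semifinite algebras. In type III their interpolation scales gave only one-sided modules, and they asked what happens for bimodules.

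A self-extension is a deformation to first order. We deal with the global problem behind it: which bimodules over a type III algebra play the part of the symmetric spaces, and into which bimodules can $L^p$ be deformed? We solve it for factors of type III$_1$, the first half in the reflexive range.

Without a trace there are no singular values, so symmetry has to be expressed in another way. What survives is that the unit vectors of a symmetric space are functions of states, multiplied by a phase. For a reflexive Orlicz space with Young function $F$, say, the map $u|x|\mapsto uF(|x|)^{1/2}$ identifies the unit sphere with that of $L^2$ and commutes with multiplication by unitaries on both sides. (See \cite{chavez} for homeomorphisms between spheres of general unitarily invariant ideals.) This property makes sense over every algebra and involves neither a reference state nor an ambient space of operators. Our main result, Theorem~\ref{main}, says the following.

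\medskip
\emph{A reflexive Banach bimodule over a factor $\M$ of type {\rm III}$_1$ whose sphere is equivariantly homeomorphic to that of $L^2(\M)$ is isometric to $L_z$ for a unique complex number $z$ with $0<\Re z<1$.}
\medskip

Here $L_z$, for $z=1/p+it$, is Haagerup's $L^p(\M)$ with the right action twisted by the modular automorphism $\sigma_t$. The theorem also characterizes the $L_z$ by an almost transitivity condition, as in Mazur's rotation problem, and among simple superreflexive bimodules. Its companion, Theorem~\ref{kadets}, needs no geometric hypothesis.

\medskip
\emph{A Banach bimodule at Kadets distance less than $1/2$ from some $L_z$ is isometric to some $L_{z'}$. The connected component of $L^2(\M)$ among all Banach bimodules is the strip $0<\Re z<1$.}
\medskip

So the $L^p$ spaces and the modular automorphisms are all that one can reach by deforming the standard bimodule. The closest earlier rigidity result known to us is due to Junge and Sherman \cite[Section 6]{js}, who showed that bimodules carrying $L^{p/2}(\M)$-valued inner products are scarce for $p\neq2$. In our results neither an inner product nor an exponent is given in advance.

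The paper is organized as follows. Section 1 introduces covariant maps, which are the ``functions of states'' with values in a bimodule, and the spaces $L_z$.

In Section 2 we show that the covariant maps with values in $L^2(\M)$ are the multiples of the identity. This is a form of Connes' bicentralizer conjecture \cite{connes}, and the statement is not new. Haagerup \cite{haagerup} proved it for injective factors and Houdayer and Marrakchi \cite{hm} in general; other proofs are in \cite{openai, zhou}. We include a proof because it is short and shows our mechanism in its simplest form. A minimax argument replaces a continuous covariant map by a Lipschitz one, and for Lipschitz maps the errors made on narrow bands of the modular spectrum have a negligible sum.

Section 3 contains the classification. Lipschitz approximation is not available in a general Banach bimodule. We use instead a quadratic estimate for matrix coefficients, which comes from the multiplicativity of certain averages. Section 4 treats deformations. It also shows that no couple of bimodules can produce a nontrivial self-extension of $L^p(\M)$, so the one-sidedness met in \cite{ccgs} is unavoidable if one interpolates couples.

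\section{Preliminaries}

Throughout, $\M$ is a factor of type III$_1$ with separable predual, $\mathcal U$ is its unitary group and $G=\mathcal U\times\mathcal U$. All nonzero projections of $\M$ are equivalent.

\subsection{Bimodules}
A bimodule is a complex Banach space $X$ with commuting unital left and right actions of $\M$ such that $\|axb\|\leq\|a\|\|x\|\|b\|$. No normality is assumed. We write $S_X$ and $B_X$ for the unit sphere and the closed unit ball. The group $G$ acts isometrically by $(u,v)x=uxv^*$. Since unitaries span $\M$, a bounded linear map is a homomorphism of bimodules if and only if it commutes with $G$. We call $X$ simple if its only closed sub-bimodules are $0$ and $X$.

By $X^*$ we mean the dual with the conjugate scalar multiplication, so that the pairing $\la x,y\ra$ is sesquilinear, as in a Hilbert space. It is a bimodule under $\la x,ayb\ra=\la a^*xb^*,y\ra$, and $\la gx,gy\ra=\la x,y\ra$ for $g\in G$.

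We fix isometries $w_1,w_2\in\M$ with $w_1w_1^*+w_2w_2^*=1$. For $x_1,x_2$ in any bimodule and $a\in\M$ we put
$$
x_1\oplus x_2=w_1x_1w_1^*+w_2x_2w_2^*,\qquad \hat a=w_1aw_2^*+w_2a^*w_1^*.
$$
Then $\hat a$ is self-adjoint, $\|\hat a\|=\|a\|$, and
\begin{equation}\label{comm}
\hat a(x_1\oplus x_2)-(x_1\oplus x_2)\hat a=w_1(ax_2-x_1a)w_2^*+w_2(a^*x_1-x_2a^*)w_1^*.
\end{equation}
Also $\la x_1\oplus x_2,y_1\oplus y_2\ra=\la x_1,y_1\ra+\la x_2,y_2\ra$.

\subsection{The standard bimodule}
We use Haagerup's spaces $L^p(\M)$ and the functional $\tr$ on $L^1(\M)=\M_*$; see \cite{px}. Put $H=L^2(\M)$. Fix a faithful normal state $\phi$, with density $d\in L^1(\M)$, and let $\xi_0=d^{1/2}$. Let $\Delta$ and $\sigma$ be its modular operator and modular group. We need the following standard facts \cite[Chapters VIII, IX, XII]{takesaki}.

\begin{itemize}
\item $\M\xi_0$ is a core for $\Delta^{1/2}$, with $\Delta^{1/2}a\xi_0=\xi_0a$ and $\Delta^{it}a\xi_0=\sigma_t(a)\xi_0$. The spectrum of $\log\Delta$ is $\R$.
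\item The kernel of $\Delta-1$ is the closed span of the vectors $e\xi_0$, where $e$ is a projection with $e\xi_0=\xi_0e$.
\item If $f$ is the Fourier transform of an integrable function, then $f(\log\Delta)$ preserves $\M\xi_0$. Let $\M_c$ be the set of those $b\in\M$ for which $b\xi_0$ has bounded spectral support with respect to $\log\Delta$. Every element of $\M$ is the strong* limit of a bounded sequence in $\M_c$.
\item For positive $\xi,\eta\in H$ one has $\|\xi-\eta\|^2\leq\|\xi^2-\eta^2\|_1$ (the Powers--St\o rmer inequality).
\item If $\Delta_\xi$ denotes the modular operator of a faithful positive vector $\xi$, then $\xi\mapsto\Delta_\xi^{it}$ is strongly continuous for each $t$.
\end{itemize}

The involution of $H$ is isometric, so (\ref{comm}) gives, for $\zeta=r\xi_0\oplus s\xi_0$ with $r,s>0$,
\begin{equation}\label{commH}
\|\hat a\zeta-\zeta\hat a\|=\sqrt2\,\|sa\xi_0-r\xi_0a\|.
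\end{equation}

The theorem of Connes and St\o rmer \cite{cs} states that any normal state of $\M$ is a norm limit of unitary conjugates of any other. It has the following consequence.

\begin{lemma}\label{transitive}
For $1<p<\infty$, every $G$-orbit in the unit sphere of $L^p(\M)$ is dense. If $e,f$ are nonzero projections, the unitaries of $e\M e$ and $f\M f$ act with dense orbits on the unit sphere of $eHf$.
\end{lemma}

\begin{proof}
The unit vectors whose left and right supports are both different from $1$ are dense in the sphere. The phase of such a vector extends to a unitary, so the vector is $u\omega^{1/p}$ with $u\in\mathcal U$ and $\omega$ a state. As $\omega\mapsto\omega^{1/p}$ is continuous \cite{raynaud}, the orbit of $d^{1/p}$ is dense. The action is isometric, so all orbits are dense. For the last assertion, identify $H$ with $eHf$ by means of isometries with range projections $e$ and $f$.
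\end{proof}

\subsection{Covariant maps and spherical vectors}

\begin{definition}
A \emph{covariant map} with values in a bimodule $X$ is a continuous map $\Phi:S_H\to X$ such that $\Phi(g\xi)=g\Phi(\xi)$ for $g\in G$ and $\xi\in S_H$. The space of these maps is denoted by $V(X)$.
\end{definition}

By Lemma~\ref{transitive} a covariant map is uniformly continuous, and $\|\Phi\|=\|\Phi(\xi)\|$ does not depend on $\xi$. Put
$$
K_\delta=\{g\in G:\|g\xi_0-\xi_0\|<\delta\},
$$
so that $K_\delta^{-1}=K_\delta$ and $K_\delta K_\delta\subset K_{2\delta}$. Call $x\in X$ \emph{spherical} if $\sup_{g\in K_\delta}\|gx-x\|\to0$ as $\delta\to0$, and let $X^\natural$ be the closed subspace of spherical vectors. For such an $x$ the map $g\xi_0\mapsto gx$ is well defined and uniformly continuous on a dense subset of $S_H$. Hence $\Phi\mapsto\Phi(\xi_0)$ is a linear isometry of $V(X)$ onto $X^\natural$. Note also that for $x\in X^\natural$ and $\e>0$ there is $C_0>0$ such that
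\begin{equation}\label{almost}
\|gx-x\|\leq\e+C_0\|g\xi_0-\xi_0\|^2\qquad(g\in G).
\end{equation}

\begin{lemma}\label{normal}
If $x\in X^\natural$ and $(a_n)$ is a bounded sequence converging strongly* to $a$, then $a_nx\to ax$ and $xa_n\to xa$ in norm.
\end{lemma}

\begin{proof}
For unitaries this follows from the continuity of the covariant map of $x$. A self-adjoint contraction $h$ is the mean of the unitaries $h\pm i(1-h^2)^{1/2}$, which depend strongly continuously on $h$.
\end{proof}

\subsection{Dilations}
Covariant maps are automatically defined, and orthogonally additive, on the whole ball. For $X=H$ the following construction is a version of the bicentralizer flow of Ando, Haagerup, Houdayer and Marrakchi \cite{ahhm}.

\begin{lemma}\label{ball}
Each $\Phi\in V(X)$ has a unique continuous extension to $B_H$, still denoted by $\Phi$, such that:
\begin{itemize}
\item[(a)] $\Phi(u\xi v^*)=u\Phi(\xi)v^*$ for all isometries $u,v\in\M$;
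\item[(b)] $\Phi(e\xi)=e\Phi(\xi)$ whenever $e,f$ are projections with $e\xi=\xi f$.
\end{itemize}
It is given by
\begin{equation}\label{ext}
\Phi(\xi)=w_1^*\,\Phi\big(\xi\oplus(1-\|\xi\|^2)^{1/2}\xi_0\big)\,w_1.
\end{equation}
\end{lemma}

\begin{proof}
If $e\xi=\xi f$, then $(2e-1,2f-1)\in G$ fixes $\xi$. So any equivariant map satisfies
\begin{equation}\label{ef}
e\xi=\xi f\quad\Longrightarrow\quad e\Phi(\xi)=\Phi(\xi)f.
\end{equation}
In particular $e\Phi(\xi)=\Phi(\xi)$ if $e\xi=\xi$.

We first check (a) on the sphere. If $u$ is an isometry and the left support $e$ of $\xi$ is not $1$, then $ue$ extends to a unitary $u'$, and $\Phi(u\xi)=u'\Phi(\xi)=u'e\Phi(\xi)=u\Phi(\xi)$. Such vectors $\xi$ are dense, and the right action is treated in the same way.

Next let $e,f\neq1$ be projections and $\xi\in eHf$. We claim that $e\Phi(\xi+\eta)$ is the same for all $\eta\in(1-e)H(1-f)$ with $\|\xi+\eta\|=1$. Indeed, if $u,v$ are unitaries of the corners of $1-e$ and $1-f$, then (\ref{ef}) gives
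$$
e\Phi(\xi+u\eta v^*)=e(e+u)\Phi(\xi+\eta)(f+v^*)=e\Phi(\xi+\eta),
$$
and Lemma~\ref{transitive} applies.

Now define the extension by (\ref{ext}). It is continuous and agrees with $\Phi$ on the sphere. It satisfies (a) because $u\oplus1$ and $v\oplus1$ are isometries. Suppose $e\xi=\xi f$ and put $e'=e\oplus0$, $f'=f\oplus0$. The unit vectors used in (\ref{ext}) for $\xi$ and for $e\xi$ both have the form $(e\xi\oplus0)+\eta$ with $\eta\in(1-e')H(1-f')$. By the claim, $e\Phi(\xi)=e\Phi(e\xi)=\Phi(e\xi)$, which is (b). Finally, (a) and (b) imply
\begin{equation}\label{add}
\Phi(\xi\oplus\eta)=\Phi(\xi)\oplus\Phi(\eta)\qquad(\|\xi\|^2+\|\eta\|^2\leq1),
\end{equation}
and this forces (\ref{ext}).
\end{proof}

For $0<r\leq1$ define $D_r:V(X)\to V(X)$ by $(D_r\Phi)(\xi)=\Phi(r\xi)$. By (\ref{ext}) these are linear contractions, they depend strongly continuously on $r$, and they commute with homomorphisms. By uniqueness, $D_rD_s=D_{rs}$. Since $\Phi(0)=0$, we have $D_r\Phi\to0$ as $r\to0$.

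\subsection{The complex $L^p$ scale}
Let $\St=\{z\in\C:0<\Re z<1\}$. For $z=1/p+it\in\St$, let $L_z$ be the space $L^p(\M)$ with its usual left action and the right action $x\cdot b=x\sigma_t(b)$. Up to isomorphism this does not depend on $\phi$; see \cite{yamagami} for an intrinsic treatment of complex exponents. The $G$-orbits in $L_z$ are those of $L^p(\M)$.

Let $x_z=d^{1/p}\in L_z$, and let $y_z$ be its norming functional, $\la x,y_z\ra=\tr(xd^{1-1/p})$. Put
$$
k_z(a,b)=\la ax_z\cdot b,y_z\ra=\tr\big(ad^{1/p}\sigma_t(b)d^{1-1/p}\big),
$$
and write $k_z(g)=\la gx_z,y_z\ra$ for $g\in G$. The bilinear form $k_z$ is separately normal and has norm one. For $b\in\M_c$ one has $d^{1/p}b=\sigma_{-i/p}(b)d^{1/p}$, and therefore
\begin{equation}\label{kz}
k_z(a,b)=\phi(a\sigma_{-iz}(b))=\la a\Delta^zb\xi_0,\xi_0\ra.
\end{equation}
By Vitali's theorem, $k_z(a,b)$ is analytic in $z\in\St$ for all $a,b\in\M$.

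\begin{lemma}\label{mazur}
The vector $x_z$ is spherical, and its covariant map $\Phi_z$ is a homeomorphism of $S_H$ onto the unit sphere of $L_z$.
\end{lemma}

\begin{proof}
The functions $z\mapsto1-\Re k_z(g)$ are harmonic and nonnegative on $\St$, and take the value $\frac12\|g\xi_0-\xi_0\|^2$ at $z=\frac12$. By Harnack's inequality, $g_n\xi_0\to\xi_0$ if and only if $\Re k_z(g_n)\to1$. As $L^p(\M)$ is uniformly convex, this happens if and only if $g_nx_z\to x_z$. So $g\xi_0\mapsto gx_z$ is a uniform homeomorphism between dense subsets of the two spheres.
\end{proof}

\section{The Hilbertian case}

\subsection{From continuous to Lipschitz}
The next lemma is a general fact about unitary representations. It is in the spirit of the Minlos--Sazonov theorem, where continuity of a positive definite function yields a quadratic bound after a small mass is discarded.

\begin{lemma}\label{lipschitz}
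The Lipschitz maps are dense in $V(H)$.
\end{lemma}

\begin{proof}
Let $x\in H^\natural$ be a unit vector, let $\e>0$, and take $C_0$ as in (\ref{almost}). It suffices to find $x'$ in the closed ball $B$ of radius $2\e$ about $x$ such that
\begin{equation}\label{lip}
\|gx'-x'\|^2\leq(C_0/\e)\|g\xi_0-\xi_0\|^2\qquad(g\in G).
\end{equation}
For a finitely supported probability $m$ on $G$ consider the positive operator $L_m=\sum_gm(g)(2-g-g^{-1})$ on $H$, so that $\la L_m\theta,\theta\ra=\sum_gm(g)\|g\theta-\theta\|^2$. Put
$$
F(x',m)=\la L_mx',x'\ra-(C_0/\e)\la L_m\xi_0,\xi_0\ra.
$$
This function is affine in $m$, and it is convex and weakly lower semicontinuous in $x'$ on the weakly compact convex set $B$. By the minimax theorem \cite{fan}, (\ref{lip}) will follow if for each $m$ we find $x'\in B$ with $F(x',m)\leq0$.

Let $\gamma=\la L_m\xi_0,\xi_0\ra$. If $\gamma=0$, the support of $m$ fixes $\xi_0$, hence also $x$, and we take $x'=x$. Otherwise let $t=\e/(2C_0\gamma)$ and $x'=e^{-tL_m}x$. Expanding the exponential series,
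$$
e^{-tL_m}=e^{-2t}\exp\Big(t\sum_gm(g)(g+g^{-1})\Big)=\sum_g\pi(g)g
$$
for a countably supported probability $\pi$ on $G$. Moreover
$$
\sum_g\pi(g)\|g\xi_0-\xi_0\|^2=2\la(1-e^{-tL_m})\xi_0,\xi_0\ra\leq2t\gamma=\e/C_0.
$$
Averaging (\ref{almost}) against $\pi$ gives $x'\in B$. By the spectral theorem,
$$
\la L_mx',x'\ra\leq\sup_{\lambda\geq0}\lambda e^{-2t\lambda}\leq\frac1{2t}=\frac{C_0\gamma}\e,
$$
that is, $F(x',m)\leq0$.
\end{proof}

\subsection{Connes' bicentralizer}
The bicentralizer of $\phi$ consists of the $b\in\M$ such that $a_nb-ba_n\to0$ strongly for every bounded sequence with $\|a_n\phi-\phi a_n\|\to0$. For such a $b$ the vector $b\xi_0$ is spherical. Indeed, if $u_n\xi_0v_n^*\to\xi_0$, then $u_n\phi u_n^*\to\phi$, so $u_nbu_n^*\xi_0\to b\xi_0$ and $u_nb\xi_0v_n^*\to b\xi_0$. Thus the following statement contains the theorem of Houdayer and Marrakchi \cite{hm} that the bicentralizer is $\C1$.

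\begin{theorem}\label{hilbert}
Every covariant map with values in $H$ is a multiple of the identity. Equivalently, $H^\natural=\C\xi_0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lipschitz} we may assume that $\Phi\in V(H)$ is Lipschitz on $S_H$, with constant $C$, and that $\|\Phi\|=1$. Put $x=\Phi(\xi_0)$ and $x(r)=r^{-1}\Phi(r\xi_0)$ for $0<r\leq1$. Let $\mu$ be the spectral measure of $\Delta^{1/2}$ at $x$.

\smallskip
\emph{Step 1: every $x(r)$ has spectral measure $\mu$.} Fix $t\in\R$ and consider $q(\xi)=\la\Delta_\xi^{it}\Phi(\xi),\Phi(\xi)\ra$ on the faithful positive vectors of $B_H$. This function is continuous and invariant under $\xi\mapsto u\xi u^*$. By the Connes--St\o rmer theorem it depends only on $\|\xi\|^2$. By (\ref{add}), $q(\xi\oplus\eta)=q(\xi)+q(\eta)$. Hence $q$ is proportional to $\|\xi\|^2$. Since $\Delta_{r\xi_0}=\Delta$, we get $\la\Delta^{it}x(r),x(r)\ra=\la\Delta^{it}x,x\ra$ for all $t$.

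\smallskip
\emph{Step 2: $\mu$ is concentrated at $1$.} Given $\rho>0$, choose $r,s>0$ with $r^2+s^2=1$ and $r/s=\rho$, and let $\zeta=r\xi_0\oplus s\xi_0$. For $a\in\M$, apply the Lipschitz condition to $\zeta$ and $e^{it\hat a}\zeta e^{-it\hat a}$ and let $t\to0$. By (\ref{comm}), (\ref{commH}) and (\ref{add}),
$$
\|sa\,x(s)-r\,x(r)a\|\leq\sqrt2\,C\|sa\xi_0-r\xi_0a\|.
$$
Put $\theta=a^*\xi_0$, so that $\xi_0a^*=\Delta^{1/2}\theta$. Divide by $s$, pair the vector on the left with $\xi_0$, and take the adjoint of the vector on the right. This gives
$$
|\la x(s),\theta\ra-\rho\la x(r),\Delta^{1/2}\theta\ra|\leq\sqrt2\,C\|(\Delta^{1/2}-\rho)\theta\|.
$$
Since $\M\xi_0$ is a core, this holds for all $\theta$ in the domain of $\Delta^{1/2}$. Let $E$ be the spectral projection of $\Delta^{1/2}$ for $I=[\rho-\e,\rho+\e]$. Letting $\theta$ run over the unit ball of $EH$ we obtain
$$
\|Ex(s)-\rho^2Ex(r)\|\leq(\sqrt2\,C+\rho)\e.
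$$
By Step 1, both $Ex(s)$ and $Ex(r)$ have norm $\mu(I)^{1/2}$. So
$$
(1-\rho^2)^2\,\mu([\rho-\e,\rho+\e])\leq(\sqrt2\,C+\rho)^2\e^2.
$$
A compact interval in $(0,\infty)\setminus\{1\}$ is thus covered by $O(1/\e)$ intervals of measure $O(\e^2)$, and so it is $\mu$-null. As $\Delta$ is injective, $\Delta x=x$.

\smallskip
\emph{Step 3.} The function $\la\Phi(\xi),\xi\ra$ on $B_H$ is continuous, $G$-invariant and additive for $\oplus$. Hence it equals $\kappa\|\xi\|^2$ for some $\kappa\in\C$. If $e$ is a projection commuting with $\xi_0$, Lemma~\ref{ball}(b) gives
$$
\la x,e\xi_0\ra=\la\Phi(e\xi_0),e\xi_0\ra=\kappa\la\xi_0,e\xi_0\ra.
$$
So $x-\kappa\xi_0$ is orthogonal to the kernel of $\Delta-1$. By Step 2 it also belongs to that kernel, and therefore $x=\kappa\xi_0$.
\end{proof}

\begin{corollary}\label{dimone}
If $\Phi\in V(X)$ is a homeomorphism of $S_H$ onto $S_X$, then $V(X)=\C\Phi$. In particular $L_z^\natural=\C x_z$.
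\end{corollary}

\begin{proof}
If $\Phi'\in V(X)$ has norm one, then $\Phi^{-1}\circ\Phi'\in V(H)$ is multiplication by a unimodular scalar $\lambda$. Hence $\Phi'(\xi)=\Phi(\lambda\xi)=\lambda\Phi(\xi)$.
\end{proof}

\section{Reflexive bimodules}

\subsection{Averaging}
The sets $K_\delta$ are not groups, but the mean ergodic argument of Alaoglu and Birkhoff \cite{ab} still applies to them. For $x$ in a bimodule, let $C_\delta(x)$ be the closed convex hull of $K_\delta x$, and put $C(x)=\bigcap_{\delta>0}C_\delta(x)$.

\begin{lemma}\label{ergodic}
Let $X$ be a superreflexive bimodule. Each set $C(x)$ contains exactly one spherical vector $Px$. The map $P$ is a contractive linear projection onto $X^\natural$, and its adjoint is the corresponding projection of $X^*$.
\end{lemma}

\begin{proof}
There is an equivalent $G$-invariant uniformly convex norm $|\cdot|$ on $X$ \cite[Proposition 2.3]{bfgm}. Let $x_\delta$ be the point of $C_\delta(x)$ of least norm $m_\delta$. As $\delta$ decreases to $0$, $m_\delta$ increases to some $m\leq|x|$. For $\delta'<\delta$ the midpoint of $x_\delta$ and $x_{\delta'}$ has norm at least $m_\delta$. So $x_\delta$ converges to some $x'\in C(x)$ with $|x'|=m$. For $g\in K_\delta$ both $x'$ and $gx'$ lie in $C_{2\delta}(x)$, so their midpoint has norm at least $m_{2\delta}$. Uniform convexity shows that $x'$ is spherical. In the same way, for $y\in X^*$ there is a spherical $y'\in C(y)$.

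A spherical functional is constant on $C(x)$, and a spherical vector is constant on $C(y)$. Hence, for any spherical $x'\in C(x)$ and $y'\in C(y)$,
$$
\la x',y\ra=\la x',y'\ra=\la x,y'\ra.
$$
This gives uniqueness, linearity and the assertion about adjoints. Contractivity for the original norm holds because $Px\in C(x)$.
\end{proof}

In particular $(X^*)^\natural$ is the dual of $X^\natural$, and every spherical vector has a spherical norming functional. By uniqueness, $P$ commutes with homomorphisms between superreflexive bimodules and acts coordinatewise on finite direct sums. So one convex combination of elements of $K_\delta$ can be chosen to approximate $P$ on finitely many vectors, even if they lie in different bimodules. By Theorem~\ref{hilbert},
\begin{equation}\label{PH}
P\theta=\la\theta,\xi_0\ra\xi_0\qquad(\theta\in H).
\end{equation}

For $\Phi\in V(X)$ and $\Psi\in V(X^*)$, we write $\la\Phi,\Psi\ra$ for the constant value of $\la\Phi(\zeta),\Psi(\zeta)\ra$ on $S_H$.

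\begin{lemma}\label{states}
For $\Phi\in V(X)$, $\Psi\in V(X^*)$, $\zeta\in S_H$ and $a\in\M$,
$$
\la a\Phi(\zeta),\Psi(\zeta)\ra=\la\Phi,\Psi\ra\la a\zeta,\zeta\ra,\qquad
\la\Phi(\zeta)a,\Psi(\zeta)\ra=\la\Phi,\Psi\ra\la\zeta a,\zeta\ra.
$$
\end{lemma}

\begin{proof}
By equivariance and density we may take $\zeta=\xi_0$, and we may assume $a=a^*$. Write $x=\Phi(\xi_0)$ and $y=\Psi(\xi_0)$. By (\ref{PH}) there are convex combinations $T_n=\sum_j\lambda_{nj}(u_{nj},v_{nj})$ of elements of $K_{1/n}$ with $T_n(a\xi_0)\to\phi(a)\xi_0$. Let $a_n=\sum_j\lambda_{nj}u_{nj}au_{nj}^*$. Since $(u,v)(ax')=uau^*\,(u,v)x'$, we have $T_n(ax')-a_nx'\to0$ for every spherical vector $x'$ of any bimodule.

Taking $x'=\xi_0$ shows that $a_n\to\phi(a)1$ strongly. Taking $x'=x$ and using Lemma~\ref{normal} gives $T_n(ax)\to\phi(a)x$. As $y$ is spherical, $\la T_n(ax),y\ra\to\la ax,y\ra$. This proves the first identity, and the second is symmetric.
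\end{proof}

\subsection{A quadratic estimate}
We come to the substitute for Lemma~\ref{lipschitz}. It rests on a multiplicativity property of the kind familiar from Olshanski's theory of spherical functions on infinite dimensional groups \cite{olshanski}.

\begin{proposition}\label{harnack}
Let $X$ be superreflexive, with $V(X)$ finite dimensional. There is a constant $C$ such that
$$
|\la(T-1)\Phi(\zeta),\Psi(\zeta)\ra|\leq C\|\Phi\|\|\Psi\|\,|\la(T-1)\zeta,\zeta\ra|
$$
for all $\Phi\in V(X)$, $\Psi\in V(X^*)$, $\zeta\in S_H$ and all convex combinations $T$ of elements of $G$.
\end{proposition}

\begin{proof}
To each $T$ attach the number $\alpha=\la T\xi_0,\xi_0\ra$ and the operator $\beta=PT|_{X^\natural}$ on $X^\natural$. Both have norm at most one. Let $\mathcal S$ be the closure of the set of these pairs $(\alpha,\beta)$.

The set $\mathcal S$ is a semigroup under coordinatewise multiplication. Indeed, given $T_1$ and $T_2$, choose convex combinations $R_n$ of elements of $G$ that converge to $P$ on $T_2\xi_0$ and on the finite dimensional space $T_2X^\natural$. By (\ref{PH}), the pair attached to $T_1R_nT_2$ converges to $(\alpha_1\alpha_2,\beta_1\beta_2)$.

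As $X^\natural$ is finite dimensional, (\ref{almost}) holds with $\e=1/4$ and a single $C_0$ for all its unit vectors. Averaging, we get $\|\beta-1\|\leq\frac14+2C_0|\alpha-1|$ on $\mathcal S$. With $\delta=1/(8C_0)$ it follows that $\|\beta-1\|\leq\frac12$ whenever $|\alpha-1|\leq\delta$.

Let $(\alpha,\beta)\in\mathcal S$ and let $n\geq1$ satisfy $n|\alpha-1|\leq\delta$. For $0\leq j\leq n$ we have $|\alpha^j-1|\leq\delta$, hence $\|\beta^j-1\|\leq\frac12$. So $\frac1n\sum_{j<n}\beta^j$ has an inverse of norm at most $2$. From
$$
(\beta-1)\,\frac1n\sum_{j=0}^{n-1}\beta^j=\frac{\beta^n-1}n
$$
we get $\|\beta-1\|\leq1/n$. If $\alpha=1$ this gives $\beta=1$. If $0<|\alpha-1|\leq\delta$, the largest admissible $n$ gives
$$
\|\beta-1\|\leq(2/\delta)|\alpha-1|,
$$
and the same bound is trivial when $|\alpha-1|>\delta$.

For spherical $x$ and $y$ we have $\la Tx,y\ra=\la\beta x,y\ra$, so the estimate holds at $\zeta=\xi_0$. Replacing $T$ by $g^{-1}Tg$ gives it at $g\xi_0$, and it extends to $S_H$ by continuity.
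\end{proof}

By a \emph{generator} we mean an operator of the form $Ax=i(hx-xk)$, with $h,k\in\M$ self-adjoint. It acts on every bimodule, it is skew-adjoint on $H$, and $e^{tA}$ is the action of $(e^{ith},e^{itk})\in G$.

\begin{corollary}\label{quadratic}
Under the hypotheses of Proposition~\ref{harnack} there is $C_1$ such that, for all generators $A$ and $B$,
$$
|\la BA\Phi(\zeta),\Psi(\zeta)\ra|\leq C_1\|\Phi\|\|\Psi\|\,\|A\zeta\|\|B\zeta\|.
$$
\end{corollary}

\begin{proof}
Assume $\|\Phi\|=\|\Psi\|=1$. Taking $T=\frac12(e^{tA}+e^{-tA})$ and letting $t\to0$ gives $|\la A^2\Phi(\zeta),\Psi(\zeta)\ra|\leq C\|A\zeta\|^2$. Apply this to $\lambda A\pm\lambda^{-1}B$ and optimize over $\lambda>0$ to get
$$
|\la(AB+BA)\Phi(\zeta),\Psi(\zeta)\ra|\leq2C\|A\zeta\|\|B\zeta\|.
$$
The commutator $AB-BA$ is a generator, so Lemma~\ref{states} gives
$$
|\la(AB-BA)\Phi(\zeta),\Psi(\zeta)\ra|\leq|\la(AB-BA)\zeta,\zeta\ra|\leq2\|A\zeta\|\|B\zeta\|.
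$$
Hence $C_1=C+1$ works.
\end{proof}

\subsection{Recovering the modular group}
Suppose $0<\dim V(X)<\infty$. The commuting operators $D_r$ have a common eigenvector. Its eigenvalue is a continuous multiplicative function of $r$ equal to $1$ at $r=1$. So there are $\Phi\neq0$ and $z\in\C$ such that
$$
\Phi(r\xi)=r^{2z}\Phi(\xi)\qquad(0<r\leq1).
$$
We then say that $\Phi$ has \emph{exponent} $z$.

\begin{proposition}\label{kernel}
Let $X$ be superreflexive, with $V(X)$ finite dimensional. Let $\Phi\in V(X)$ have norm one and exponent $z$, and put $x=\Phi(\xi_0)$. Then $z\in\St$ and
\begin{equation}\label{formula}
\la axb,y\ra=\la x,y\ra\,k_z(a,b)\qquad(a,b\in\M,\ y\in(X^*)^\natural).
\end{equation}
\end{proposition}

\begin{proof}
For $r,s>0$ with $r^2+s^2=1$, let $\zeta=r\xi_0\oplus s\xi_0$. By (\ref{add}),
$$
\Phi(\zeta)=r^{2z}x\oplus s^{2z}x,\qquad\Psi(\zeta)=\Psi(r\xi_0)\oplus\Psi(s\xi_0)
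$$
for every $\Psi\in V(X^*)$. Since $D_r\Phi\to0$, we have $\Re z>0$. Choose $\Psi$ with $\la\Phi,\Psi\ra=1$. Lemma~\ref{states}, with $a=w_1w_1^*$, gives $r^{2z}\la x,\Psi(r\xi_0)\ra=r^2$. Since $D_r\Psi\to0$, we have $\Re z<1$.

Now let $\Psi\in V(X^*)$ be arbitrary and let $a,b\in\M$. Consider the generators
$$
Ax'=i(\hat bx'-x'\hat b),\qquad Bx'=i\,\widehat{a^*}\,x'.
$$
Then $\|B\zeta\|\leq\|a\|$, while $\|A\zeta\|=\sqrt2\,\|sb\xi_0-r\xi_0b\|$ by (\ref{commH}). By (\ref{comm}), $-BA\Phi(\zeta)=a^*x_1\oplus ax_2$, where
$$
x_1=r^{2z}b^*x-s^{2z}xb^*,\qquad x_2=s^{2z}bx-r^{2z}xb.
$$
Corollary~\ref{quadratic} bounds $\la a^*x_1,\Psi(r\xi_0)\ra+\la ax_2,\Psi(s\xi_0)\ra$. Using it for both $a$ and $ia$ separates the two terms, and we obtain
$$
|\la a(s^{2z}bx-r^{2z}xb),\Psi(s\xi_0)\ra|\leq\sqrt2\,C_1\|\Psi\|\|a\|\,\|sb\xi_0-r\xi_0b\|.
$$
On the finite dimensional space $V(X^*)$ the operators $D_s$ are invertible, being powers of operators close to the identity, and $D_s^{-1}$ is continuous in $s$. So for a given $y\in(X^*)^\natural$ we can arrange $\Psi(s\xi_0)=y$, with $\|\Psi\|$ locally bounded in $s$.

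Fix $a$, $y$ and $R>0$, and write $s/r=e^{\nu/2}$. By Lemma~\ref{states}, $\la abx,y\ra=\la x,y\ra\la ab\xi_0,\xi_0\ra$. Hence there is a constant $C_2$ such that
\begin{equation}\label{band}
\big|\la axb,y\ra-\la x,y\ra e^{z\nu}\la ab\xi_0,\xi_0\ra\big|\leq C_2\|(e^{\nu/2}-\Delta^{1/2})b\xi_0\|
\end{equation}
for all $b\in\M$ and $|\nu|\leq R+1$.

Suppose that $b\xi_0$ has spectral support in $[-R,R]$ with respect to $\log\Delta$. Choose a smooth $f\geq0$, supported in $[-1,1]$, with $\sum_{j\in\mathbb Z}f(t-j)=1$. Given $N\geq1$, put $f_j(t)=f(Nt-j)$ and define $b_j\in\M$ by $b_j\xi_0=f_j(\log\Delta)b\xi_0$. Then $b=\sum_jb_j$, where only the indices $|j|\leq RN+1$ occur, and $\sum_j\|b_j\xi_0\|^2\leq\|b\xi_0\|^2$. Apply (\ref{band}) to $b_j$ with $\nu=j/N$. The right hand sides add up to at most
$$
O(1/N)\sum_j\|b_j\xi_0\|=O(N^{-1/2}).
$$
On the other hand, $\sum_je^{zj/N}f_j(t)\to e^{zt}$ uniformly on $[-R,R]$ as $N\to\infty$. Therefore
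$$
\la axb,y\ra=\la x,y\ra\la a\Delta^zb\xi_0,\xi_0\ra.
$$
By (\ref{kz}) this is (\ref{formula}) for $b\in\M_c$. The general case follows from Lemma~\ref{normal} and the normality of $k_z$.
\end{proof}

\begin{corollary}\label{exponent}
The map $\Phi_z$ has exponent $z$. Consequently the bimodules $L_z$, $z\in\St$, are pairwise non-isomorphic.
\end{corollary}

\begin{proof}
By Corollary~\ref{dimone}, $\Phi_z$ has some exponent $z'$, which is an isomorphism invariant of $L_z$. The functional $y_z$ is spherical, being the only norming functional of $x_z$. So (\ref{formula}) gives $k_z=k_{z'}$, and $\Delta^z=\Delta^{z'}$ on $\M_c\xi_0$. As the spectrum of $\log\Delta$ is $\R$, we get $z=z'$.
\end{proof}

\begin{corollary}\label{embed}
In the situation of Proposition~\ref{kernel}, suppose that the functionals $gy$, with $g\in G$ and $y\in(X^*)^\natural$, separate the points of $X$. Then there is an isometric homomorphism $J:L_z\to X$ with $Jx_z=x$.
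\end{corollary}

\begin{proof}
The orbit of $x_z$ is dense in the sphere of $L_z$. So every $l\in L_z$ can be written as $l=\sum_nc_ng_nx_z$, with $\sum_n|c_n|$ as close to $\|l\|$ as we wish. Put $Jl=\sum_nc_ng_nx$. By (\ref{formula}),
$$
\la gJl,y\ra=\la x,y\ra\la gl,y_z\ra\qquad(g\in G,\ y\in(X^*)^\natural).
$$
By the separation hypothesis, $Jl$ does not depend on the series chosen, and $J$ is linear and commutes with $G$. Clearly $\|J\|\leq1$. If $y$ is a spherical norming functional of $x$, the identity above gives $\|Jl\|\geq\sup_g|\la gl,y_z\ra|=\|l\|$.
\end{proof}

\subsection{The classification}
We can now prove the main result.

\begin{theorem}\label{main}
Let $\M$ be a factor of type {\rm III}$_1$ with separable predual and let $X$ be a reflexive Banach $\M$-bimodule. The following are equivalent.
\begin{itemize}
\item[(a)] $X$ is isometrically isomorphic, as a bimodule, to $L_z$ for some (necessarily unique) $z\in\St$.
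\item[(b)] There is a $G$-equivariant homeomorphism of $S_H$ onto $S_X$.
\item[(c)] $G$ has a dense orbit in $S_X$, and $V(X)\neq0$.
\item[(d)] $X$ is simple and superreflexive, and $0<\dim V(X)<\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
Lemma~\ref{mazur} gives (a)$\Rightarrow$(b), and Lemma~\ref{transitive} gives (b)$\Rightarrow$(c). The uniqueness of $z$ is Corollary~\ref{exponent}.

(c)$\Rightarrow$(d). All orbits in $S_X$ are dense, so $X$ is simple. A reflexive space whose isometry group has a dense orbit in the sphere is uniformly convex and uniformly smooth; see \cite{finet} and the survey \cite{cfr}. (The reason is that the ball has a strongly exposed point and a point of Fr\'echet smoothness, and their orbits are dense.) By Corollary~\ref{dimone} it remains to see that a norm one $\Phi\in V(X)$ is a homeomorphism onto $S_X$. Put $x=\Phi(\xi_0)$. Since $Gx$ is dense in $S_X$, it is enough to show that $g_nx\to x$ implies $g_n\xi_0\to\xi_0$.

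Let $y$ be the norming functional of $x$, which is spherical, and write $g_n=(u_n,v_n)$. By uniform smoothness, $g_ny\to y$. Lemma~\ref{states} gives
$$
\phi(u_n^*au_n)=\la ag_nx,g_ny\ra\longrightarrow\la ax,y\ra=\phi(a)
$$
uniformly for $\|a\|\leq1$. By the Powers--St\o rmer inequality $(u_n,u_n)\xi_0\to\xi_0$, and hence $(u_n,u_n)x\to x$. So $g_n'=(u_n,u_n)^{-1}g_n$ satisfies $g_n'x\to x$. But $g_n'$ is a right multiplication, so Lemma~\ref{states} yields $\la g_n'\xi_0,\xi_0\ra=\la g_n'x,y\ra\to1$. Thus $g_n'\xi_0\to\xi_0$, and $g_n\xi_0\to\xi_0$.

(d)$\Rightarrow$(a). Take a norm one $\Phi\in V(X)$ having an exponent $z$. The common kernel of the functionals $gy$, with $g\in G$ and $y\in(X^*)^\natural$, is a closed sub-bimodule. It does not contain $\Phi(\xi_0)$, so it is $0$. Corollary~\ref{embed} gives an isometric homomorphism $L_z\to X$, which is onto because $X$ is simple.
\end{proof}

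\section{Deformations}

\subsection{The Kadets distance}
We use the bimodule version of the distance studied by Kalton and Ostrovskii \cite{ko}. For bimodules $X$ and $Y$, let $d_K(X,Y)$ be the infimum of the Hausdorff distances between $B_X$ and $B_Y$, taken over all isometric homomorphic embeddings of $X$ and $Y$ into a third bimodule $Z$. Gluing two such ambient bimodules by a push-out gives the triangle inequality.

\begin{theorem}\label{kadets}
Let $\M$ be a factor of type {\rm III}$_1$ with separable predual.
\begin{itemize}
\item[(a)] If $X$ is any Banach bimodule with $d_K(X,L_z)<\frac12$ for some $z\in\St$, then $X$ is isometrically isomorphic to $L_{z'}$ for some $z'\in\St$.
\item[(b)] For $z,z'\in\St$,
$$
\tfrac12\sup_{0<r\leq1}|r^z-r^{z'}|\leq d_K(L_z,L_{z'})\leq\sup_{g\in G}|k_z(g)-k_{z'}(g)|.
$$
\item[(c)] The map $z\mapsto L_z$ is a homeomorphism of $\St$ onto the connected component of $L^2(\M)$ in the space of isometry classes of Banach bimodules.
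\end{itemize}
\end{theorem}

\begin{proof}
We begin with a remark. If $X$ and $Y$ are superreflexive sub-bimodules of an arbitrary bimodule $Z$, then
\begin{equation}\label{contract}
\|Px-Py\|_Z\leq\|x-y\|_Z\qquad(x\in X,\ y\in Y).
\end{equation}
Indeed, $(Px,Py)$ lies in the closed convex hull of the orbit of $(x,y)$ in $X\times Y$.

(a) Embed $X$ and $L_z$ in some $Z$ so that each point of either unit ball is within $\e<\frac12$ of the other ball.

First, $X$ is superreflexive. Otherwise, by James' theorem \cite{james}, for $2\e<\vartheta<1$ and every $n$ there are $x_1,\dots,x_n\in B_X$ and functionals $f_1,\dots,f_n$ of norm at most one with $f_i(x_j)=\vartheta$ for $i\leq j$ and $f_i(x_j)=0$ for $i>j$. Extend the $f_i$ to $Z$ and choose $l_j\in B_{L_z}$ within $\e$ of $x_j$. For each $i$, the convex hulls of $\{l_j:j<i\}$ and $\{l_j:j\geq i\}$ are at distance at least $\vartheta-2\e$. For large $n$ this is impossible in the superreflexive space $L_z$.

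Next, $\dim X^\natural=1$. By (\ref{contract}) there is $x\in X^\natural$ with $\|x-x_z\|\leq\e$, and so $X^\natural\neq0$. Let $f$ be a norm one extension of $y_z$ to $Z$. If $x'\in X^\natural$ is a unit vector, (\ref{contract}) and Corollary~\ref{dimone} give $c\in\C$ with $\|x'-cx_z\|\leq\e$. Hence $|f(x')|\geq|c|-\e\geq1-2\e>0$, and $f$ is injective on $X^\natural$.

Finally, let $x'$ be any unit vector of $X$ and let $0<\eta<1-2\e$. Choose $l\in B_{L_z}$ with $\|x'-l\|\leq\e$, and $g\in G$ such that $gl$ is within $\eta$ of $\|l\|x_z$. By (\ref{contract}),
$$
\|Pgx'\|\geq\|Pgl\|-\e\geq1-2\e-\eta>0.
$$
So some spherical functional does not vanish at $gx'$, and the separation hypothesis of Corollary~\ref{embed} holds. We get an isometric homomorphism $J:L_{z'}\to X$ whose range contains $x$. Moreover $x'$ is within $2\e+\eta<1$ of $\|l\|g^{-1}x$, which is in the range of $J$. By Riesz's lemma, $J$ is onto.

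(b) Suppose $L_z$ and $L_{z'}$ are embedded in $Z$ with unit balls at Hausdorff distance less than $\e$. By (\ref{contract}) there is $c\in\C$ with $\|x_z-cx_{z'}\|\leq\e$, that is, $\|\Phi_z-c\Phi_{z'}\|\leq\e$ in $V(Z)$. The operator $D_r-r^{2z'}$ has norm at most $2$ on $V(Z)$. By Corollary~\ref{exponent} it sends $\Phi_z-c\Phi_{z'}$ to $(r^{2z}-r^{2z'})\Phi_z$. This proves the first inequality.

For the second, consider on $L_z\times L_{z'}$ the $G$-invariant seminorm
$$
(l,l')\longmapsto\sup_{g\in G}|\la gl,y_z\ra+\la gl',y_{z'}\ra|.
$$
By the Russo--Dye theorem, its separated completion is a bimodule in our sense. It contains $L_z$ and $L_{z'}$ isometrically. In it, the distance from $gx_z$ to $gx_{z'}$ equals the right hand side of (b) for every $g$, and these two orbits are dense in the spheres.

(c) The functions $z\mapsto k_z(g)$ are analytic and bounded by $1$, hence equicontinuous. By (b), $z\mapsto L_z$ is continuous. If $L_{z_n}\to L_z$, then $r^{z_n}\to r^z$ uniformly on $(0,1]$. Integrating gives $1/(1+z_n)\to1/(1+z)$, so $z_n\to z$. Thus the map is a homeomorphism onto a connected set containing $L_{1/2}=L^2(\M)$. By (a), this set is open and closed.
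\end{proof}

For an automorphism $\alpha$ of $\M$, let $H_\alpha$ be $H$ with the right action twisted by $\alpha$. The modular automorphisms can now be recognized by Banach space geometry alone.

\begin{corollary}
The bimodule $H_\alpha$ lies in the Kadets component of $H$ if and only if $\alpha$ is the composition of an inner automorphism and a modular automorphism $\sigma_t$.
\end{corollary}

\begin{proof}
The Hilbert spaces among the $L_z$ are the $L_{1/2+it}=H_{\sigma_t}$. Two bimodules $H_\alpha$ and $H_\beta$ are isometrically isomorphic exactly when $\alpha$ and $\beta$ differ by an inner automorphism.
\end{proof}

\subsection{Interpolation couples}
Although the $L_z$ depend continuously on $z$, they do not form the interpolation scale of a couple of bimodules. In fact no nonconstant scale of this kind passes through any of them. For the self-extension attached to a couple we refer to \cite[Section 1.4]{ccgs}.

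\begin{proposition}
Let $(X_0,X_1)$ be a compatible couple of Banach $\M$-bimodules and put $X_t=[X_0,X_1]_t$. Suppose that $X_\theta$ is isomorphic to $L_z$, as a bimodule, for some $0<\theta<1$ and $z\in\St$. Then $X_t=X_\theta$, with equivalent norms, for all $0<t<1$, and the self-extension of $X_\theta$ induced by the couple splits.
\end{proposition}

\begin{proof}
The Banach spaces $X_t$ depend continuously on $t\in(0,1)$ for the Kadets distance \cite{ko}. By the argument in Theorem~\ref{kadets}(a), all of them are superreflexive. Let $0<s<\theta<t<1$ and $\theta=(1-\eta)s+\eta t$. By reiteration \cite{cwikel}, $X_\theta=[X_s,X_t]_\eta$.

The intersection $Y=X_s\cap X_t$ is a superreflexive bimodule which is dense in $X_\theta$. Since $P$ commutes with the inclusion and is nonzero on $X_\theta$, there is a nonzero $\Phi\in V(Y)$. As a map into $X_\theta$, it corresponds to a multiple of $\Phi_z$. By Lemma~\ref{mazur} every vector of $X_\theta$ is then a multiple of a value of $\Phi$, and so $Y=X_\theta$. The open mapping theorem gives
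$$
\max(\|x\|_s,\|x\|_t)\leq C\|x\|_\theta\leq C'\|x\|_s^{1-\eta}\|x\|_t^\eta\qquad(x\in Y).
$$
Hence the three norms are equivalent on $Y$, and by density $X_s=X_\theta=X_t$.

Consequently every function $f$ in the Calder\'on space of $(X_0,X_1)$ is a bounded analytic $X_\theta$-valued function on $s<\Re w<t$, with a bound proportional to $\|f\|$. By Cauchy's estimate, $\|f'(\theta)\|_\theta\leq C''\|f\|$. So the derivation of the couple is bounded, and the extension it induces splits.
\end{proof}

\subsection{The role of the hypotheses}
The type of $\M$ enters through Lemma~\ref{transitive}. Orlicz spaces show that Theorem~\ref{main} has no semifinite counterpart, and we have not treated the types III$_\lambda$ with $\lambda<1$. Reflexivity is used to obtain the projection $P$. We do not know whether condition (b) of Theorem~\ref{main}, without reflexivity, adds anything beyond the predual and its modular twists. Nor do we know whether $V(X)$ is automatically finite dimensional when $X$ is simple and superreflexive.

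\end{document}
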